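# Strong cosmic censorship for charged black holes with collisionless matter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove strong cosmic censorship, in Christodoulou's formulation, for the spherically symmetric Einstein–Maxwell–Vlasov system near any subextremal Reissner–Nordström(–de Sitter) black hole whose exterior has a stable circular orbit. This covers every subextremal charge when $0\le\Lambda M^2\le 3\cdot10^{-4}$. In particular it covers near-extremal de Sitter black holes, where the conjecture is expected to fail for scalar, electromagnetic and gravitational perturbations. For all small smooth data, the metric extends continuously across a Cauchy horizon. For an open and dense set of such data, it has no future extension, symmetric or not, with continuous metric and locally square integrable Christoffel symbols. The main ingredient is a nonlinear lower bound on the number of particles that fall into the black hole at late times.

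## 1 Introduction

The vector field method of Fajman, Joudioux and Smulevici [FJS17] turns the conservation of particle number into decay estimates for velocity averages. It was developed with the Einstein–Vlasov system in view, and the stability of Minkowski space for that system is now known [FJS21, LT20, Ta17]. Near a black hole, massive particles need not disperse. We show that this lack of decay has a strong consequence for the black hole interior.

We study the Einstein–Maxwell–Vlasov system for neutral particles of unit mass,
$$
\mathrm{Ric}-\tfrac12Rg+\Lambda g=8\pi\big(T[f]+T^{\rm Max}[F]\big),\qquad dF=d{\star}F=0,\qquad p^\alpha\partial_{x^\alpha}f-\Gamma^i_{\alpha\beta}p^\alpha p^\beta\partial_{p^i}f=0. \tag{1.1}
$$
Here $\Lambda\ge0$, the function $f\ge0$ is defined on the future unit mass shell, and $T[f]_{\alpha\beta}=\int fp_\alpha p_\beta\,d\mu$.

#### Cauchy horizons and strong cosmic censorship

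The Reissner–Nordström(–de Sitter) solutions have $f=0$ and metric $-D_0dt^2+D_0^{-1}dr^2+r^2\sigma_{\mathbb S^2}$, with
$$D_0(r)=1-\frac{2M}r+\frac{e^2}{r^2}-\frac\Lambda3r^2 .$$
We always assume that $e\neq0$ and that the parameters are *subextremal*: $D_0$ has simple positive zeros $r_-<r_+<r_c$, with $r_c=\infty$ if $\Lambda=0$. The maximal globally hyperbolic development ends at the Cauchy horizon $r=r_-$, whose surface gravity is $\kappa=-\frac12D_0'(r_-)$. It extends smoothly beyond this horizon, in many different ways.

Penrose's strong cosmic censorship conjecture says that this loss of predictability is not generic. In Christodoulou's formulation [Ch09], generic developments should have no extension whose metric is continuous with Christoffel symbols in $L^2_{\rm loc}$. This is the natural class for weak solutions. For $\Lambda=0$ and a spherically symmetric scalar field, the $C^2$ formulation is a theorem of Luk and Oh [LO19], building on work of Dafermos [Da03, Da14].

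#### The effect of a cosmological constant

When $\Lambda>0$, waves decay exponentially outside the black hole, and this decay competes with the blue-shift $e^{\kappa v}$ inside [HV17, CGNS18]. Near extremality $\kappa$ is small. Computations of quasinormal modes indicate that the conjecture then fails for scalar fields [CCDHJ18], for gravitational and electromagnetic perturbations [DRS18], and for charged scalar fields [DRS19]. The best known remedies use rough initial data [DS18] or quantum fields [HWZ20].

We show that smooth classical matter suffices, as long as the black hole can hold a particle in orbit.

#### The main results

A timelike geodesic with angular momentum $L$ moves in the potential $V_L=D_0\cdot(1+L^2/r^2)$. Our hypothesis is the existence of a stable circular orbit:

**(H)** For some $L$, the function $V_L$ has a local minimum in $(r_+,r_c)$.

By Appendix A, (H) holds for *every* subextremal charge if $0\le\Lambda M^2\le3\cdot10^{-4}$.

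Fix a smooth spherically symmetric Cauchy hypersurface $\Sigma$ of the reference solution that avoids the bifurcation spheres.

- If $\Lambda=0$, then $\Sigma\simeq\mathbb R\times\mathbb S^2$ has two asymptotically flat ends.
- If $\Lambda>0$, we take $\Sigma\simeq\mathbb S^1\times\mathbb S^2$, with one black hole, one cosmological region and two static regions.

Let $\mathcal X_P$ be the set of smooth spherically symmetric initial data for (1.1) on $\Sigma$, with charge $e$, such that $f_0$ is supported in $|p|\le P$. When $\Lambda=0$ we also require asymptotic flatness, and that $f_0$ be supported in $|x|\le P$, where $x$ is the coordinate on $\mathbb R$. We give $\mathcal X_P$ the $C^\infty_{\rm loc}$ topology.

**Theorem 1 (Global structure).** *For every $P$ there is a neighbourhood $\mathcal N\subset\mathcal X_P$ of the reference data with the following property. The maximal development of any data in $\mathcal N$ contains a future set $\mathcal I$ inside the black hole such that:*

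1. *every timelike geodesic that does not enter $\mathcal I$ is future complete;*
2. *$\mathcal I=\{u+v\ge0\}\times\mathbb S^2$ in suitable null coordinates, $r\ge r_-/2$ in $\mathcal I$, and the metric extends continuously across the Cauchy horizons $\{v=\infty\}$ and $\{u=\infty\}$.*

A *future extension* of a spacetime $(\mathcal M,g)$ is a smooth isometric embedding into a Lorentzian manifold of the same dimension, such that some future directed timelike curve of $\mathcal M$ reaches the boundary of $\mathcal M$ there.

**Theorem 2 (Strong cosmic censorship).** *Assume (H) and let $P$ be large. Then $\mathcal N$ can be chosen so that it has an open and dense subset $\mathcal G$ with the following property. The maximal development of data in $\mathcal G$ has no future extension with metric in $C^0\cap W^{1,2}_{\rm loc}$.*

**Remark 1.1.** The extension is not assumed to be spherically symmetric or to solve any equation, and its differentiable structure is arbitrary. By Theorem 1, the condition $W^{1,2}_{\rm loc}$ cannot be dropped.

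**Remark 1.2.** The generic set is explicit: $\mathcal G=\{f_0>0\text{ on }\mathcal K\}$. Here $\mathcal K$ is a small compact neighbourhood, in phase space, of one family of circular orbits in each static region. The perturbations that give density are compactly supported, so for $\Lambda=0$ the theorem also holds in the usual weighted topologies.

**Remark 1.3.** The results concern small, spherically symmetric perturbations. We make no claim about censorship when (H) fails.

#### Lower bounds for velocity averages

Just inside the innermost stable circular orbit lie unstable circular orbits with arbitrarily small Lyapunov exponent $\lambda$. Particles that linger near such an orbit feed the black hole at a rate no smaller than about $e^{-3\lambda v}$, and we may take $\lambda\ll\kappa$.

The exterior need not settle down, and derivatives of $f$ may grow. We therefore never commute the Vlasov equation to obtain global estimates. Instead we use three facts.

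- In spherical symmetry the curvature is controlled pointwise by the area radius, the mass function and $T[f]$. Jacobi fields then preserve the slow rate for all time.
- Conservation of particle number controls the mass function and the area radius up to the Cauchy horizon.
- The matter makes a non-negative contribution to the Ricci curvature in timelike directions. A $W^{1,2}$ extension would bound a weighted integral of this contribution, and we show that the integral diverges along *every* timelike curve in $\mathcal I$.

#### Aside: related work

Singular Cauchy horizons caused by a prescribed influx of null dust go back to Hiscock [Hi81]. Our interior estimates follow the scheme of [Da03, Da14]. The use of the particle flux and the continuation argument come from Dafermos and Rendall [DR16], who studied strong cosmic censorship for collisionless matter without charge. The weights near the horizons express the red-shift effect of [DRo09], and Jacobi fields were used for Vlasov matter in [Ta17].

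The exterior problem near Schwarzschild is studied in [VR22, Eo26]. Shen, Song and Wan [SSW26] construct weak null singularities for the Einstein–Vlasov system without symmetry. There the singularity is prescribed in the geometric data and $T[f]$ stays bounded, whereas here the matter creates it.

For inextendibility below $C^2$, see Sbierski [Sb22] for Lipschitz extensions and Cameron and Sbierski [CS26] for spherically symmetric extensions with Christoffel symbols in $L^s_{\rm loc}$. The preprint [OA26] treats generic $W^{1,2}$ inextendibility near Kerr, in vacuum with $\Lambda=0$. To our knowledge, Theorem 2 is the first proof of Christodoulou's formulation for generic smooth data near a Reissner–Nordström–de Sitter black hole.

#### Structure of the article

Section 2 contains the equations and the choice of constants. Section 3 treats the region outside $\mathcal I$, and Section 4 proves the lower bound on the late infall. Section 5 treats $\mathcal I$ and completes the proof of Theorem 1. Theorem 2 is proved in Section 6. Appendix A deals with circular orbits and Appendix B with the constraint equations.

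## 2 Preliminaries

### 2.1 The equations in spherical symmetry

We write $\mathcal M=\mathcal Q\times\mathbb S^2$ and $g=g_{\mathcal Q}+r^2\sigma_{\mathbb S^2}$, with $g_{\mathcal Q}=-\Omega^2du\,dv$. The charge $e$ is constant. The mass function $\varpi$ is defined by
$$|\nabla r|^2=D:=1-\frac{2\varpi}r+\frac{e^2}{r^2}-\frac\Lambda3r^2 .$$
A prime on $D$ denotes $\partial_r$ at fixed $\varpi$. Let $*$ be the parallel endomorphism of $T\mathcal Q$ given by $*\partial_v=\partial_v$ and $*\partial_u=-\partial_u$.

Each particle has a conserved angular momentum $L$. From now on $p$ is the component of its momentum along $\mathcal Q$, so that $g(p,p)=-w$, where $w=1+L^2/r^2$. If $\chi$ is the rapidity of $p$, then $d\mu=\pi r^{-2}dL^2d\chi$. We write $T=T[f]$ and set
$$\mathfrak n=\int fw\,d\mu,\qquad p_T=\int f\frac{L^2}{2r^2}\,d\mu\le\frac{\mathfrak n}2 .$$

Let $K$ be the Gauss curvature of $\mathcal Q$. For $X,Y$ tangent to $\mathcal Q$, the Einstein equations give
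$$\nabla^2r(X,Y)=\tfrac12D'g(X,Y)-4\pi r\,T(*X,*Y), \tag{2.1}$$
$$X(\varpi)=4\pi r^2\,T(*X,*\nabla r),\qquad K=-\tfrac12D''-4\pi\mathfrak n-8\pi p_T. \tag{2.2}$$
Timelike geodesics satisfy $\nabla_pp=L^2r^{-3}\nabla r$. Let a dot denote $d/ds$, where $s$ is proper time, and let $E=(*p)(r)$. Then
$$\ddot r=-\tfrac12(Dw)'-4\pi r\,T(*p,*p),\qquad \dot E=-4\pi r\,T(p,*p),\qquad E^2=\dot r^2+Dw. \tag{2.3}$$

In null coordinates we have $\partial_u\partial_v\log\Omega^2=\frac12\Omega^2K$ and
$$\partial_v(\Omega^{-2}\partial_vr)=-4\pi r\,\Omega^{-2}T_{vv},\qquad \partial_u(\Omega^{-2}\partial_ur)=-4\pi r\,\Omega^{-2}T_{uu}, \tag{2.4}$$
$$
\begin{aligned}
\partial_u\partial_v(r^2)&=-\tfrac12\Omega^2\big(1-e^2r^{-2}-\Lambda r^2-4\pi r^2\mathfrak n\big),\\
\partial_u\partial_v\log(r\Omega^2)&=\tfrac14\Omega^2\big(r^{-2}-3e^2r^{-4}+\Lambda-4\pi\mathfrak n-16\pi p_T\big).
\end{aligned}\tag{2.5}
$$

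The net number of particles that cross a curve $c(y)$ in $\mathcal Q$ is
$$4\pi\int r^2\int f\,g(*p,c')\,d\mu\,dy. \tag{2.6}$$
The same formula holds for any subfamily of particles. A particle crosses an achronal null segment at most once.

### 2.2 Null frames and continuation

A *null frame* is a pair of future directed vector fields $\ell_+\parallel\partial_v$ and $\ell_-\parallel\partial_u$ with $g(\ell_+,\ell_-)=-2$. Its connection form $\theta$ is defined by $\nabla_X\ell_\pm=\pm\theta(X)\ell_\pm$. Writing $p=p^+\ell_++p^-\ell_-$, we have
$$4p^+p^-=w,\qquad \dot p^\pm=\mp\theta(p)p^\pm-\frac{L^2}{2r^3}\,\ell_\mp r. \tag{2.7}$$
The *frame length* of a causal curve is the integral of the sum of the two components of its tangent. We write $|T|$ for the size of $T$ in the frame.

We use the standard existence theory and Cauchy stability [CB71, Ri13]; see [DR16, KU24] for spherical symmetry. We regard $\mathcal Q$, or its universal cover, as a subset of the $(u,v)$-plane.

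**Lemma 2.1.** *Let $\mathcal T$ be the closed region bounded by a compact achronal curve in $\mathcal Q$ and by two null segments joining its ends to a point $q$ in its future. Suppose that the interior of $\mathcal T$ lies in $\mathcal Q$, and that $r^{\pm1}$, $\Omega^{\pm2}$ and the components $p^u,p^v$ on $\operatorname{supp}f$ are bounded there. Then $q\in\mathcal Q$.*

*Proof.* Replacing $q$ by a point of $\mathcal T\setminus\mathcal Q$ with $u+v$ minimal, we may assume $\mathcal T\setminus\{q\}\subset\mathcal Q$. Since $f$ and the momenta are bounded, so is $T$. By (2.5) the first derivatives of $r$ and $\log\Omega^2$ are bounded, and by (2.1)–(2.2) so is the curvature of $g$.

The Jacobi equation now bounds the differential of the geodesic flow on $\operatorname{supp}f$, and hence $\partial f$. Differentiating (2.5) bounds the second derivatives of $r$ and $\log\Omega^2$. For $k\ge2$, the equations for $\partial^kf$ and $\partial^{k+1}(r,\log\Omega^2)$ are linear in these quantities, with coefficients bounded by induction. Grönwall's inequality therefore bounds all derivatives. The solution extends smoothly to $q$, and local existence and maximality give $q\in\mathcal Q$. ∎

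**Corollary 2.2.** *Let $\gamma$ be a causal curve in the domain of dependence of an initial curve, which is either complete and spacelike or a pair of null segments. Suppose that the part of $J^-(\gamma)$ above the initial curve carries a null frame, adapted to that curve, in which $\theta$, $r^{\pm1}$, the momenta in $\operatorname{supp}f$ and the frame lengths of all causal curves are bounded. Then $\gamma$ has a future endpoint in $\mathcal Q$.*

Here *adapted* means that, in regular null coordinates on the initial curve, $\partial_v=A\ell_+$ and $\partial_u=B\ell_-$ with $A$ and $B$ comparable to $1$ on that curve.

*Proof.* The identity $[\partial_u,\partial_v]=0$ gives $\partial_u\log A=-\theta(\partial_u)$ and $\partial_v\log B=\theta(\partial_v)$. So $A$, $B$ and $\Omega^2=4AB$ are bounded above and below. Thus $\gamma$ has an endpoint in the plane, and Lemma 2.1 applies to it. ∎

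### 2.3 Choice of constants

The following lemma is proved in Appendix A.

**Lemma 2.3.** *If (H) holds, there are $r_0\in(r_+,r_c)$, $L_0>0$ and $0<\lambda\le\kappa/100$ such that*
$$V_{L_0}'>0\ \text{ on }[r_+,r_0),\qquad V_{L_0}'(r_0)=0,\qquad V_{L_0}''(r_0)=-2\lambda^2 .$$

For Theorem 1 alone, $r_0$ may be any point of $(r_+,r_c)$. For Theorem 2, let $\mathcal K$ be a small compact neighbourhood of the initial conditions on $\Sigma$ of the orbits $(r_0,L_0)$ in the two static regions. We take $P$ so large that $\mathcal K$ lies in the interior of the set where $f_0$ may be supported.

Fix $r_1>r_-$ close to $r_-$, with $r_1<\min_\Sigma r$, and put $\delta=-D_0(r_1)>0$. The required smallness of $\delta$ is determined in Section 5 and depends only on $M,e,\Lambda,r_0,L_0$. If $\Lambda>0$, fix $R$ larger than $r_c$ and $\max_\Sigma r$. If $\Lambda=0$, put $R=\infty$.

Choose a point $x_{\rm R}\in\Sigma$ in the right static region. We take $r(x_{\rm R})=r_0$ if $\Lambda>0$, and we take $x_{\rm R}$ beyond the support of the matter if $\Lambda=0$. Choose $x_{\rm L}$ in the same way on the left. In the reference solution, the set
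$$J^+(\Sigma)\cap\{r_1\le r\le R\}\setminus\big(I^+(x_{\rm R})\cup I^+(x_{\rm L})\big)$$
is compact if $\Lambda>0$. If $\Lambda=0$, it is the union of a compact set and the domains of dependence of the two ends. In the perturbed solutions these two domains are exactly Reissner–Nordström, by Birkhoff's theorem.

Given $\varepsilon>0$, we choose $\mathcal N$ so that $f_0\le\varepsilon$ and the solution is $\varepsilon$-close in $C^2$ to the reference solution on a fixed large compact set. On that set the momenta are bounded independently of $\varepsilon$. Everywhere, $f\le\varepsilon$ and $L\le C$ on $\operatorname{supp}f$, and the total number of particles is at most $C\varepsilon$.

The parameter $\varepsilon$ is chosen last. Constants $C,c>0$ do not depend on it, and $C_0$ depends only on $M,e,\Lambda$.

## 3 The exterior regions

Let $\mathcal E$ be the set of $x\in J^+(x_{\rm R})$ such that $r_1\le r\le R$ on $J^+(x_{\rm R})\cap J^-(x)$. On this side, $\ell_+$ is outgoing and $\ell_-$ is ingoing. The left side is treated by exchanging $u$ and $v$. Particles enter $\mathcal E$ through compact null segments, on which Cauchy stability applies.

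**Proposition 3.1.** *For small $\varepsilon$, the region $\mathcal E$ carries a null frame with the following properties.*

1. *$|\varpi-M|+|T|\le C\varepsilon$. The quantities $\theta$ and $\ell_\pm r$ are bounded, and $\ell_-r\le-c$ where $r\le r_0+c$.*
2. *Along any timelike geodesic, $p^\pm$ are bounded in terms of $L$ and their values on entering $\mathcal E$.*
3. *Every timelike geodesic that stays in $\mathcal E$ is future complete.*
4. *The future boundary of $\mathcal E$ consists of a spacelike half-line $\{r=r_1\}$ and, if $\Lambda>0$, a spacelike half-line $\{r=R\}$. Both have infinite length.*

### 3.1 Proof for $\Lambda>0$

Let $h=A_0(r-r_0)$, with $A_0$ so large that $h^2+D_0>0$ on $[r_1,R]$. Put $\alpha_\pm=h\pm\sqrt{h^2+D}$. Since $\alpha_+\alpha_-=-D$, we may look for a frame with $\ell_\pm r=\alpha_\pm$.

As bootstrap assumptions in the past of a point of $\mathcal E$, we suppose that this frame exists, that $|\varpi-M|\le\sqrt\varepsilon$, and that $p^\pm\le P_1$ on $\operatorname{supp}f$. Then $|T|\le C(P_1)\varepsilon\le\sqrt\varepsilon$.

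*The connection.* The vector $n=\frac12(\ell_++\ell_-)$ satisfies $n(r)=h$. Differentiating this identity gives
$$\sqrt{h^2+D}\;\theta(X)=h'X(r)-\nabla^2r(X,n).$$
By (2.1), $\theta(\ell_\pm)=\pm\alpha_\pm'+O(\sqrt\varepsilon)$, where $\alpha_\pm$ are now evaluated at $\varpi=M$.

*The momenta.* On $[r_1,R]$, the function $\alpha_+$ vanishes only at $r_+$ and $\alpha_-$ only at $r_c$, in both cases with positive derivative. Let
$$\omega_+=e^{-B(r-r_+)^2},\qquad\omega_-=e^{-B(r-r_c)^2}.$$
For $B$ large we have $\alpha_\pm\omega_\pm'/\omega_\pm-\alpha_\pm'\le-c$. By (2.7), the quantity $\mathcal P=\omega_+p^++\omega_-p^-$ then satisfies
$$\dot{\mathcal P}\le-c\mathcal P^2+C(1+L^2),$$
with constants independent of $P_1$. This proves property 2, and it improves the momentum assumption if $P_1$ is large.

*The mass.* Integrate (2.2) along the past ingoing ray up to the boundary of $J^+(x_{\rm R})$. We have
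$$|T(*\ell_-,*\nabla r)|\le CP_1\int f\,|g(p,\ell_-)|\,d\mu .$$
So (2.6) gives $|\varpi-M|\le C(P_1)\varepsilon$.

*The frame.* We have $\alpha_-\le-c$ on $[r_1,r_0]$ and $\alpha_+\ge c$ on $[r_0,R]$. Hence each point is reached from the timelike curve $\{r=r_0\}$ by a null segment of bounded frame length. On that curve the frame is fixed by $D\ge c$ and $n(r)=0$. Since $\theta$ is bounded, the frame cannot degenerate. This closes the bootstrap and proves property 1.

*Completeness.* Let $\tau$ be proper time on $\{r=r_0\}$, extended as a constant along the null segments just described. In $\{r\le r_0\}$ we have $\ell_-\tau=0$ and $|\ell_-\log(\ell_+\tau)|\le C$, so $c\le\ell_+\tau\le C$. The symmetric statement holds in $\{r\ge r_0\}$. For small $c_1>0$, the Lipschitz function $t=\tau+c_1|r-r_0|$ therefore satisfies $c\le\ell_\pm t\le C$.

Thus frame length is comparable to the increment of $t$. By Corollary 2.2, $t\to\infty$ along every inextendible causal curve that stays in $\mathcal E$. Along a timelike geodesic $\dot t$ is bounded, which gives property 3. The curve $\{r=r_0\}$ has $\tau\in[0,\infty)$, and all the null rays leaving it reach $r=r_1$ or $r=R$. There $\nabla r$ is uniformly timelike, which gives property 4. ∎

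### 3.2 Proof for $\Lambda=0$

On the outgoing ray from $x_{\rm R}$, the solution is Reissner–Nordström with mass $M+O(\varepsilon)$. In this subsection we normalize $v$ to be its Eddington–Finkelstein advanced time on that ray. Put
$$\ell_+=\partial_v,\qquad\ell_-=4\Omega^{-2}\partial_u,\qquad a=-2\Omega^{-2}\partial_ur .$$
Then $\ell_-r=-2a$, $\ell_+r=D/(2a)$, $\theta(\ell_-)=0$ and $\theta(\ell_+)=\partial_v\log\Omega^2$. On the initial ray, $a=1$ and $\theta(\ell_+)=D'/2$.

Assume as a bootstrap that $\frac12\le a\le2$, $|\varpi-M|\le\sqrt\varepsilon$, and $p^\pm\le P_1$ on $\operatorname{supp}f$. Then $|T|\le C(P_1)\varepsilon$. Since $p^+\ge1/(4P_1)$ on $\operatorname{supp}f$, formula (2.6) also gives
$$\int r^2|T|\,|dr|\le C(P_1)\varepsilon$$
along every ingoing ray. Integrate (2.2), (2.4) and $\ell_-(\theta(\ell_+))=2K$ inwards. This yields
$$|\varpi-M|+|a-1|+r^2\big|\theta(\ell_+)-\tfrac12D_0'\big|\le C(P_1)\varepsilon .$$

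Choose weights with $(\log\omega_+)'=-B(r-r_+)r^{-3}$ and $\omega_-=e^{-1/r}$. Both are bounded above and below on $[r_1,\infty)$. For $B$ large, $\frac12D_0(\log\omega_+)'-\frac12D_0'\le-cr^{-2}$. So (2.7) gives, for $\mathcal P=\omega_+p^++\omega_-p^-$,
$$\dot{\mathcal P}\le r^{-2}\big(-c\mathcal P^2+C(1+L^2)\big),$$
with constants independent of $P_1$. This closes the bootstrap and proves properties 1 and 2.

Where $v$ is bounded, so are $r$ and the frame lengths of causal curves. By Corollary 2.2, $v\to\infty$ along every inextendible causal curve that stays in $\mathcal E$. Since $\dot v=p^+$ is bounded along timelike geodesics, property 3 follows. Every ingoing ray reaches $r=r_1$, which gives property 4. ∎

### 3.3 The cosmological region and the interior boundary

The half-lines $\{r=r_1\}$ from the two sides, together with a compact piece controlled by Cauchy stability, form a complete spacelike curve $\Gamma$. If $\Lambda>0$, the half-lines $\{r=R\}$ similarly form a complete spacelike curve $\Gamma'$.

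Both curves are closed subsets of $\mathcal Q$, so they meet the past of any point in a compact set. Their causal futures therefore coincide with their future domains of dependence. We define $\mathcal I=J^+(\Gamma)$.

**Proposition 3.2.** *If $\Lambda>0$, every timelike geodesic in $J^+(\Gamma')$ is future complete.*

*Proof.* Let $n$ be the future unit vector parallel to $\nabla r$, and put $b=n(r)=\sqrt{-D}$. Write $p=p^nn+p^*{*n}$, so that $E=bp^*$. Assume as a bootstrap that $|\varpi-M|\le\sqrt\varepsilon\,r$ and that $|p^*|\le P_2$ on $\operatorname{supp}f$. Then $cr\le b\le Cr$. The angular components of the momenta are $O(1/r)$, so $|T|\le C(P_2)\varepsilon r^{-2}$.

Along the integral curves of $n$, equation (2.2) gives $|d\varpi/dr|\le C(P_2)\varepsilon$. Along any timelike geodesic $\dot r=bp^n$, and (2.3) gives
$$|dE/dr|\le C(P_2)\,\varepsilon\, r^{-2}(1+L+|E|).$$
These estimates close the bootstrap for $P_2$ large. They also show that $\dot r\le C_\gamma r$ on each timelike geodesic $\gamma$.

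Where $r$ is bounded, so are the frame lengths of causal curves and the connection form $\theta(X)=-b^{-1}\nabla^2r(X,*n)$. By Corollary 2.2, $r\to\infty$ along $\gamma$. This takes infinite proper time. ∎

Propositions 3.1 and 3.2 prove part 1 of Theorem 1.

On $\Gamma$ we now fix null coordinates such that
$$\Gamma=\{u+v=0\},\qquad\Omega^2=-D,\qquad\partial_ur=\partial_vr=-\tfrac12\Omega^2, \tag{3.1}$$
with $v\to+\infty$ at the right end. The first two conditions imply the third, and $v$ takes all real values because $\Gamma$ is complete. We extend $u$ and $v$ to $\mathcal I$, and $v$ to $\mathcal E$, as constants along null rays.

## 4 The late infall of particles

**Proposition 4.1.** *Assume (H), and suppose that $f_0>0$ on $\mathcal K$. Then there is a family of particles, called late particles, with the following properties.*

1. *Each has $L\le L_0+1$ and crosses $\Gamma$ with $E\ge c_0:=\frac12V_{L_0}(r_0)^{1/2}$.*
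2. *The number $\nu(j)$ of late particles that cross $\Gamma$ with $v\ge j$ satisfies $\nu(j)\ge c(f_0)\,e^{-3\lambda j}$ for all large $j$.*

*The same holds on the left side, with $u$ and $-E$ in place of $v$ and $E$.*

*Proof.* **Step 1: a block around the circular orbit.** Put
$$x=r-r_0,\qquad\xi=\dot r+\lambda x,\qquad\zeta=\dot r-\lambda x,\qquad\mathcal B=\{|\xi|\le\eta,\ |\zeta|\le2\eta\}.$$
In $\mathcal B$, equation (2.3) and Proposition 3.1 give
$$\dot\xi=\lambda\xi+\mathrm{err},\qquad\dot\zeta=-\lambda\zeta+\mathrm{err},\qquad|\mathrm{err}|\le C\big(x^2+|L-L_0|+\varepsilon\big).$$
We choose first $\eta$, then an interval $J\ni L_0$, and then $\varepsilon$ so small that $|\mathrm{err}|\le\lambda\eta/4$ in $\mathcal B$ for $L\in J$. Trajectories can then leave $\mathcal B$ only through $\xi=\pm\eta$, and they do so transversally. Shrinking $J$, we also have $V_L'>0$ on $[r_+,r_0-\eta/(4\lambda)]$ for $L\in J$.

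Fix a short spacelike segment in the interior of $\mathcal E$ that crosses $\{r=r_0\}$ and lies in the region of Cauchy stability. Consider the geodesics with $L\in J$ that start at a point $z$ of this segment with $|x|\le\eta/(2\lambda)$, with initial value $\xi=\sigma\in[-\eta,\eta]$. They start in $\mathcal B$. If $\eta$, $J$ and $\varepsilon$ are small, they come from $\mathcal K$, so $f\ge c(f_0)>0$ on them. The Liouville measure on this family is comparable to $dz\,dL\,d\sigma$.

Fix $z$ and $L$, and let $S(\sigma)$ be the proper time of exit from $\mathcal B$. The values of $\sigma$ that exit through $\xi=-\eta$, and those that exit through $\xi=\eta$, form two disjoint relatively open sets. They contain $-\eta$ and $\eta$ respectively. Let $[-\eta,\sigma_*)$ be the component of the first set that contains $-\eta$. The geodesic $\sigma_*$ never exits, and it is complete by Proposition 3.1. Hence $S(\sigma)\to\infty$ as $\sigma\uparrow\sigma_*$.

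**Step 2: the rate.** We cannot differentiate the error term above, so we use Jacobi fields. For fixed $L$, the trajectories are the timelike geodesics of $\hat g=w\,g_{\mathcal Q}$, with proper time $d\hat s=w\,ds$. By (2.1)–(2.2), the Gauss curvature of $\hat g$ is
$$\hat K=\frac1w\Big(K-\frac12\Box_{\mathcal Q}\log w\Big)=-\frac1{2w}\Big(\frac{V_L'}w\Big)'+O(\varepsilon).$$
Let $w_0=1+L_0^2/r_0^2$. At $(r_0,L_0)$ the main term equals $\lambda^2/w_0^2$. We may therefore assume that $|\hat K|\le(2\lambda/w_0)^2$ and $w\le\frac32w_0$ in $\mathcal B$.

Our geodesics all start from $z$ with unit $\hat g$-speed, so their variation in $\sigma$ is a normal Jacobi field. Its component $y$ along the unit normal satisfies $y''=\hat Ky$, with $y(0)=0$ and $|y'(0)|\le C$. Since $\nabla^2r$ is bounded, as long as the geodesic stays in $\mathcal B$ we have
$$|\partial_\sigma\xi|\le C(|y|+|y'|)\le Ce^{2\lambda\hat s/w_0}.$$

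Let $\hat S(\sigma)$ be the exit time measured by $\hat s$. By transversality, $|\hat S'|\le Ce^{2\lambda\hat S/w_0}$ on $[-\eta,\sigma_*)$. So $e^{-2\lambda\hat S/w_0}$ is Lipschitz in $\sigma$ and tends to $0$ at $\sigma_*$. As $\hat S\le\frac32w_0S$, we obtain
$$e^{-3\lambda S(\sigma)}\le C(\sigma_*-\sigma).$$
Hence $S\ge s$ on a subinterval of $[-\eta,\sigma_*)$ of length at least $ce^{-3\lambda s}$. Integrating over $z$ and $L$, we find that at least $c(f_0)e^{-3\lambda s}$ particles exit through $\xi=-\eta$ after proper time $s$.

**Step 3: the plunge.** The late particles are those of our family that exit through $\xi=-\eta$ after a fixed large proper time. At exit they have $|\zeta|\le\eta/2$, and hence $x\le-\eta/(4\lambda)$ and $\dot r\le-\eta/4$.

On the interval from $r_1$ to the exit radius, $V_L$ is largest at the exit radius. So the solution of $\ddot r=-\frac12V_L'$ with these initial values crosses $r=r_1$ transversally, in bounded time. By (2.3), the particle does the same when $\varepsilon$ is small, and $E$ changes by $O(\varepsilon)$ on the way. At exit, $E$ is close to $V_{L_0}(r_0)^{1/2}$. This proves property 1.

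**Step 4: advanced time.** By (3.1), $a=-2\Omega^{-2}\partial_ur$ equals $1$ on $\Gamma$. By (2.4), $a=1+O(\varepsilon)$ in $\mathcal E\cap\{r\le r_0+c\}$. From $E-\dot r=-2p^u\partial_ur$ and $\Omega^2p^up^v=w$ we get
$$\dot v=\frac{a\,w}{E-\dot r}.$$
On the unperturbed circular orbit this equals $(w_0/D_0(r_0))^{1/2}>1$. So we may assume $\dot v\ge1$ in $\mathcal B$. A late particle with exit time at least $s$ therefore crosses $\Gamma$ with $v\ge s-C$. Property 2 now follows from Step 2. ∎

## 5 The black hole interior

Put $P_u=-g(p,\partial_u)$ and $P_v=-g(p,\partial_v)$. Then $4P_uP_v=\Omega^2w$, and the geodesic equations give
$$\dot P_v=\tfrac12w\,\partial_v\log\Omega^2-L^2r^{-3}\partial_vr, \tag{5.1}$$
together with the symmetric equation for $P_u$.

**Proposition 5.1.** *If $\delta$, and then $\varepsilon$, are small enough, then $\mathcal I=\{u+v\ge0\}$, and in $\mathcal I$*
$$r_-/2\le r\le r_1,\qquad\Omega^2\le2\delta e^{-\kappa(u+v)/2},\qquad T_{uu}+T_{vv}\le C\varepsilon. \tag{5.2}$$
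*Along any timelike geodesic in $\mathcal I$, $P_u$ and $P_v$ change by at most $C_0(1+L^2)\sqrt\delta$.*

*Proof.* On $\Gamma$ we have $\Omega^2=\delta+O(\varepsilon)$, and $P_u,P_v\le C$ on $\operatorname{supp}f$. Differentiating $\partial_vr=D/2$ along $\Gamma$ and using (2.1)–(2.2), we find there
$$\partial_v\log\Omega^2=\tfrac12D'+O(\varepsilon)=-\kappa+O(\delta)+O(\varepsilon),$$
where the constant in $O(\delta)$ depends only on $M,e,\Lambda$. The same holds for $\partial_u$. By (2.4), both null derivatives of $r$ are negative in $\mathcal I$.

Assume, in the past of a point of $\mathcal I$, that
$$r\ge r_-/2,\qquad|\partial_u\log\Omega^2+\kappa|+|\partial_v\log\Omega^2+\kappa|\le\kappa/2,\qquad P_u,P_v\le P_3\ \text{ on }\operatorname{supp}f .$$
The bound on $\Omega^2$ in (5.2) follows at once.

*The matter terms.* On $\operatorname{supp}f$ we have $\Omega^2/(4P_3)\le P_v\le P_3$. Also $d\mu=\pi r^{-2}dL^2\,dP_v/P_v$. Therefore, with constants depending on $P_3$,
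$$T_{vv}=\int fP_v^2\,d\mu\le C\varepsilon,\qquad\Omega^2\mathfrak n\le C\varepsilon\,\Omega^2\big(1+|\log\Omega^2|\big)\le C\varepsilon\,\Omega. \tag{5.3}$$

*The metric.* Integrating (2.5) in $u$ from $\Gamma$ gives
$$|\partial_vr|+|\partial_v\log\Omega^2+\kappa|\le C_0\delta+C\varepsilon,$$
and likewise for $\partial_u$. This improves the second assumption.

*The momenta.* Any causal curve in $\mathcal I$ has length at most $\frac12\int\Omega\,(du+dv)\le C_0\sqrt\delta$. So (5.1) gives the stated bound on the change of $P_u$ and $P_v$. This improves the third assumption if $P_3$ is large.

*The area radius.* By (2.4) and (3.1),
$$-\partial_vr(u,v)=\tfrac12\Omega^2(u,v)+\int_{-u}^v4\pi\,(rT_{vv})(u,v')\,\frac{\Omega^2(u,v)}{\Omega^2(u,v')}\,dv' .$$
The ratio in the integral is at most $e^{-\kappa(v-v')/2}$. Moreover $T_{vv}\le P_3\int fP_v\,d\mu$, so (2.6) gives $\int T_{vv}\,dv'\le C\varepsilon$. Integrating in $v$, we obtain $r_1-r\le C_0\delta+C\varepsilon$. This improves the first assumption.

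The estimates therefore hold throughout $\mathcal I$. On bounded subsets of the half-plane they also bound $\Omega^{-2}$, $p^u$ and $p^v$. Lemma 2.1 shows that $\mathcal I$ is the whole half-plane. ∎

*End of the proof of Theorem 1.* Restrict $u$ to a compact interval $[u_0,u_1]$. By (5.2) and (5.3), the right-hand sides of (2.5) are integrable up to $v=\infty$. So $r(u,v)$ and $\log\big(\Omega^2(u,v)/\Omega^2(u_0,v)\big)$ converge uniformly as $v\to\infty$. For $r$ we also use that it is monotone and bounded on $u=u_0$.

The coordinate $\tilde v$ defined by $d\tilde v=\Omega^2(u_0,v)\,dv$ is bounded. In the coordinates $(u,\tilde v)$, the metric extends continuously and non-degenerately to the boundary, and hence across it. The horizon $u=\infty$ is treated in the same way. ∎

**Lemma 5.2.** *If $\delta$ is small, a late particle that enters $\mathcal I$ at $v=v_*$ satisfies $P_v\ge c_0/2$ and $v_*\le v\le v_*+1$ throughout $\mathcal I$. Along it, $u\to\infty$.*

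*Proof.* On $\Gamma$ we have $E=P_v-P_u$, so $P_v\ge c_0$ there. Proposition 5.1 gives $P_v\ge c_0/2$ afterwards. Hence
$$\frac{dv}{du}=\frac{\Omega^2w}{4P_v^2}\le\frac{w}{c_0^2}\,\Omega^2,$$
and the integral of the right-hand side in $u$ is at most $1$ for small $\delta$. The trajectory is inextendible, so $u+v\to\infty$ along it. ∎

## 6 Inextendibility

Let $\mathcal G=\{f_0>0\text{ on }\mathcal K\}\cap\mathcal N$. This set is open because $\mathcal K$ is compact, and it is dense by Appendix B. From now on the data belong to $\mathcal G$.

### 6.1 Divergence along every timelike curve

**Proposition 6.1.** *Let $\gamma:[y_0,y_1)\to\mathcal M$ be a smooth future inextendible timelike curve in $\mathcal I$ with $\frac12\le-g(\gamma',\gamma')\le2$. Then $y_1<\infty$ and*
$$\int_{y_0}^{y_1}(y_1-y)^{3/4}\,T(\gamma',\gamma')\,dy=\infty .$$

*Proof.* The projection of $\gamma$ to $\mathcal Q$ is timelike and inextendible, so $u+v\to\infty$ along it. By symmetry we may assume $v\to\infty$. The projection is then a graph $u=U(v)\ge u_0$.

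Put $t=y_1-y$. Let $\gamma_j$ be the part of $\gamma$ with $v\ge j$, and let $t_j$ be its parameter length. By (5.2),
$$t_j\le C\int_{\gamma_j}\Omega\,(du+dv)\le C_\gamma e^{-\kappa j/4}. \tag{6.1}$$
In particular $y_1<\infty$.

We first compare $T(\gamma',\gamma')$ with $T_{vv}$. Let $Y=P_uu'+P_vv'$, and let $Z$ be the angular part of $\gamma'$. Since $\gamma'$ is timelike,
$$Y\ge(w\,\Omega^2u'v')^{1/2}\ge\sqrt w\,|Z| .$$
The angular part of the particle's momentum has length $\sqrt{w-1}$. So the product of its full momentum with $\gamma'$ has absolute value at least $\big(1-\sqrt{1-1/w}\big)Y\ge Y/(2w)$. As $w$ is bounded on $\operatorname{supp}f$,
$$T(\gamma',\gamma')\ge c\,T_{vv}\,(v')^2. \tag{6.2}$$

Now let $j$ be large. A late particle that enters $\mathcal I$ at $v_*\ge j$ starts at $u=-v_*<u_0$. By Lemma 5.2 it reaches $u=\infty$ with $v\in[v_*,v_*+1]$. Its net number of crossings of the projection of $\gamma_j$ is therefore one.

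Apply (2.6) to these particles. We have $g(*p,\gamma')=P_vv'-P_uu'\le P_vv'$, and $P_v\ge c_0/2$ for them. Hence
$$\nu(j)\le C\int_{\gamma_j}T_{vv}\,v'\,dy\le C\Big(\int_{\gamma_j}t^{3/4}\,T_{vv}(v')^2\,dy\Big)^{1/2}\Big(\int_{\gamma_j}t^{-3/4}\,T_{vv}\,dy\Big)^{1/2}.$$
Since $T_{vv}$ is bounded, the last integral is at most $Ct_j^{1/4}$. By (6.1), (6.2) and Proposition 4.1,
$$\int_{\gamma_j}t^{3/4}\,T(\gamma',\gamma')\,dy\ge c\,\nu(j)^2\,t_j^{-1/4}\ge c(f_0,\gamma)\,e^{(\kappa/16-6\lambda)j}.$$
The right-hand side tends to infinity because $\lambda\le\kappa/100$. ∎

### 6.2 Proof of Theorem 2

We use the following description of continuous extensions. It is due to Galloway, Ling and Sbierski [GLS18]; see [Sb22, Section 2.2] for this form.

> Let $(\mathcal M,g)$ be smooth, time-oriented and globally hyperbolic, and suppose it has a future extension with continuous metric. Then the extension has a smooth chart $(x^0,x)\in(-\varepsilon_0,\varepsilon_0)\times(-\varepsilon_1,\varepsilon_1)^3$, in which the metric is as close as we wish to the Minkowski metric, and there is a Lipschitz function $\Phi$, with these properties. The set $W=\{x^0<\Phi(x)\}$ lies in $\mathcal M$, and $\partial_0$ is future directed there. The graph of $\Phi$ lies in the boundary of $\mathcal M$. Finally, $W$ contains a future inextendible timelike geodesic of $\mathcal M$ that ends on the graph.

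Suppose that there is a future extension with metric in $C^0\cap W^{1,2}_{\rm loc}$, and take such a chart. The geodesic has finite length, so by Theorem 1 it enters the interior of $\mathcal I$. Since $\mathcal I$ is a future set, there is a non-empty open set of $x$ for which the line $x^0\mapsto(x^0,x)$ lies in $\mathcal I$ near its endpoint on the graph.

Put $t=\Phi(x)-x^0$. Choose a smooth cut-off $\varphi\ge0$, compactly supported in the chart and equal to $1$ near one of these endpoints. Proposition 6.1 applies to each of the lines, and Tonelli's theorem gives
$$\int_W\varphi\,t^{3/4}\,T(\partial_0,\partial_0)\,d^4x=\infty. \tag{6.3}$$

On the other hand, let $X$ be timelike and let $\mathbf p$ be the full momentum of a particle. Then $g(\mathbf p,X)^2\ge-g(X,X)$, and $T^{\rm Max}(X,X)\ge0$. So (1.1) gives
$$\mathrm{Ric}(X,X)\ge8\pi\int f\Big(g(\mathbf p,X)^2+\tfrac12g(X,X)\Big)d\mu+\Lambda g(X,X)\ge4\pi T(X,X)+\Lambda g(X,X). \tag{6.4}$$

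For $\beta>0$, the function $\psi_\beta=\varphi\cdot(t^{3/4}-\beta)_+$ is Lipschitz and compactly supported in $W$, where the metric is smooth. It satisfies $|\partial\psi_\beta|\le Ct^{-1/4}$ uniformly in $\beta$, and $t^{-1/4}\in L^2(W)$. In the chart,
$$\mathrm{Ric}_{00}=\partial_\mu\Gamma^\mu_{00}-\partial_0\Gamma^\mu_{\mu0}+\text{(terms quadratic in the Christoffel symbols)},$$
and the Christoffel symbols are square integrable on $\operatorname{supp}\varphi$. One integration by parts therefore gives
$$\int_W\psi_\beta\,\mathrm{Ric}_{00}\,d^4x\le C,$$
with $C$ independent of $\beta$. By (6.4) and monotone convergence as $\beta\to0$, the integral in (6.3) is finite. This contradiction proves Theorem 2. ∎

## Appendix A. Circular orbits

Let $q(r)=r^2-3Mr+2e^2$, so that $(D_0/r^2)'=-2q/r^5$. By Rolle's theorem, $q$ has one root in $(r_-,r_+)$ and one root $r_{\rm ph}\in(r_+,r_c)$. In particular $e^2<9M^2/8$ and $r_{\rm ph}\le3M$.

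The function $\frac12r^3D_0'=Mr-e^2-\frac\Lambda3r^4$ is concave, and it is positive at $r_+$ and at $r_{\rm ph}$. Hence $V_L'=D_0'-2L^2q/r^5$ is positive on $[r_+,r_{\rm ph}]$. For $r>r_{\rm ph}$,
$$V_L'=\frac{2q}{r^5}\big(\mathcal L-L^2\big),\qquad\mathcal L(r)=\frac{r^2\big(Mr-e^2-\frac\Lambda3r^4\big)}{q(r)},$$
and $\mathcal L\to+\infty$ as $r\downarrow r_{\rm ph}$.

*Proof of Lemma 2.3.* Let $V_L$ have a local minimum at $r_s$. Then $r_s>r_{\rm ph}$, $\mathcal L(r_s)\ge0$ and $\mathcal L'(r_s)\ge0$. By concavity, $\mathcal L>0$ on $(r_{\rm ph},r_s)$. Let $r_I\le r_s$ be the first zero of $\mathcal L'$ beyond $r_{\rm ph}$.

For $r_0\in(r_{\rm ph},r_I)$, put $L_0^2=\mathcal L(r_0)$. Then $V_{L_0}'>0$ on $[r_+,r_0)$ and $V_{L_0}'(r_0)=0$. Moreover $V_{L_0}''(r_0)=2q\mathcal L'/r^5$, evaluated at $r_0$, is negative and tends to $0$ as $r_0\uparrow r_I$. ∎

**Lemma A.1.** *Hypothesis (H) holds for all subextremal parameters with $0\le\Lambda M^2\le3\cdot10^{-4}$.*

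*Proof.* Scale so that $M=1$, and put $z=e^2\in(0,9/8)$. The functions $D_0$ and $\mathcal L$ are positive on $[6,10]$, and
$$\mathcal L(10)-\mathcal L(6)\ge\frac{100(10-z)}{70+2z}-\frac{36(6-z)}{18+2z}-\frac{10}7 .$$
At $z=0$ the right-hand side equals $6/7$. Its derivative is $1080(18+2z)^{-2}-9000(70+2z)^{-2}$, which is positive on $[0,9/8]$. So $\mathcal L'>0$ at some $r_s\in(6,10)$. Then $V_L$ has a strict local minimum at $r_s$ for $L^2=\mathcal L(r_s)$. ∎

## Appendix B. Density of $\mathcal G$

Parametrize $\Sigma/SO(3)$ by $x$, with length element $\ell\,dx$ and future unit normal $n$. In this appendix a prime on $r$, $a$, $b$ or $\varpi$ denotes $d/dx$. Put
$$a=n(r),\qquad b=(*n)(r)=r'/\ell,$$
so that $D=b^2-a^2$. Let $k$ be the radial component of the second fundamental form. By (2.1), the constraint equations are
$$\frac{a'}\ell-kb=-4\pi r\,T(n,*n),\qquad\frac{b'}\ell-ka=\frac12D'-4\pi r\,T(n,n). \tag{B.1}$$
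Eliminating $k$ gives
$$\varpi'=4\pi r^2\ell\int f_0\,p^nE\,d\mu,\qquad p^n=-g(p,n). \tag{B.2}$$
Since $\Sigma$ avoids the bifurcation spheres, $(a,b)\ne0$ on the compact arc used below, for all data in $\mathcal N$. So, conversely, (B.2) determines a unique smooth $k$ that satisfies both equations in (B.1).

Take any data in $\mathcal N$. Let $I$ be a compact arc running from the left static region to the right one, across the horizons $r=r_+$, and containing the projection of $\mathcal K$ in its interior. We keep $r(x)$ fixed. The map $(\ell,a)\mapsto(r'/\ell)^2-a^2$ is a submersion. So there are smooth functions $\ell(x,\varpi)$ and $a(x,\varpi)$ that solve $b^2-a^2=D(r,\varpi)$ and agree with the given data when $\varpi=\varpi(x)$. With this choice, (B.2) becomes a scalar ordinary differential equation for $\varpi$.

Choose smooth admissible distribution functions $g_1,g_2\ge0$, supported over the interior of $I$ in the left and right static regions respectively, with $g_1+g_2>0$ on $\mathcal K$. Solve (B.2) on $I$ with $f_0+\sigma_1g_1+\sigma_2g_2$ in place of $f_0$, starting from the original value of $\varpi$ at the left end.

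In the static regions, $E$ has the sign of $b$, which is negative on the left and positive on the right. Hence the value of $\varpi$ at the right end of $I$ has non-zero derivatives of opposite signs in $\sigma_1$ and $\sigma_2$. By the implicit function theorem, for each small $\sigma_1>0$ there is a $\sigma_2>0$, tending to $0$ with $\sigma_1$, that leaves this value unchanged.

The resulting data are smooth, satisfy the constraints, and agree with the given data outside $I$. They belong to $\mathcal G$ and converge to the given data in $C^\infty$ as $\sigma_1\to0$. ∎

## References

- [CB71] Y. Choquet-Bruhat, Problème de Cauchy pour le système intégro-différentiel d'Einstein–Liouville, *Ann. Inst. Fourier* 21 (1971).
- [CCDHJ18] V. Cardoso, J. L. Costa, K. Destounis, P. Hintz, A. Jansen, Quasinormal modes and strong cosmic censorship, *Phys. Rev. Lett.* 120 (2018).
- [CGNS18] J. L. Costa, P. M. Girão, J. Natário, J. D. Silva, On the occurrence of mass inflation for the Einstein–Maxwell-scalar field system with a cosmological constant and an exponential Price law, *Comm. Math. Phys.* 361 (2018).
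- [Ch09] D. Christodoulou, *The formation of black holes in general relativity*, EMS, 2009.
- [CS26] P. Cameron, J. Sbierski, Spherically symmetric inextendibility of weak null singularities with Christoffel symbols in $L^s_{\rm loc}$, arXiv:2609.05167.
- [Da03] M. Dafermos, Stability and instability of the Cauchy horizon for the spherically symmetric Einstein–Maxwell-scalar field equations, *Ann. of Math.* 158 (2003).
- [Da14] M. Dafermos, Black holes without spacelike singularities, *Comm. Math. Phys.* 332 (2014).
- [DR16] M. Dafermos, A. D. Rendall, Strong cosmic censorship for surface-symmetric cosmological spacetimes with collisionless matter, *Comm. Pure Appl. Math.* 69 (2016).
- [DRo09] M. Dafermos, I. Rodnianski, The red-shift effect and radiation decay on black hole spacetimes, *Comm. Pure Appl. Math.* 62 (2009).
- [DRS18] O. J. C. Dias, H. S. Reall, J. E. Santos, Strong cosmic censorship: taking the rough with the smooth, *JHEP* 10 (2018).
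- [DRS19] O. J. C. Dias, H. S. Reall, J. E. Santos, Strong cosmic censorship for charged de Sitter black holes with a charged scalar field, *Class. Quantum Grav.* 36 (2019).
- [DS18] M. Dafermos, Y. Shlapentokh-Rothman, Rough initial data and the strength of the blue-shift instability on cosmological black holes with $\Lambda>0$, *Class. Quantum Grav.* 35 (2018).
- [Eo26] S. Eo, Nonlinear phase mixing in Einstein–Vlasov system near Schwarzschild spacetime, arXiv:2609.13394.
- [FJS17] D. Fajman, J. Joudioux, J. Smulevici, A vector field method for relativistic transport equations with applications, *Anal. PDE* 10 (2017).
- [FJS21] D. Fajman, J. Joudioux, J. Smulevici, The stability of the Minkowski space for the Einstein–Vlasov system, *Anal. PDE* 14 (2021).
- [GLS18] G. J. Galloway, E. Ling, J. Sbierski, Timelike completeness as an obstruction to $C^0$-extensions, *Comm. Math. Phys.* 359 (2018).
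- [Hi81] W. A. Hiscock, Evolution of the interior of a charged black hole, *Phys. Lett. A* 83 (1981).
- [HV17] P. Hintz, A. Vasy, Analysis of linear waves near the Cauchy horizon of cosmological black holes, *J. Math. Phys.* 58 (2017).
- [HWZ20] S. Hollands, R. M. Wald, J. Zahn, Quantum instability of the Cauchy horizon in Reissner–Nordström–de Sitter spacetime, *Class. Quantum Grav.* 37 (2020).
- [KU24] C. Kehle, R. Unger, Extremal black hole formation as a critical phenomenon, arXiv:2402.10190.
- [LO19] J. Luk, S.-J. Oh, Strong cosmic censorship in spherical symmetry for two-ended asymptotically flat initial data I, *Ann. of Math.* 190 (2019); II, *Ann. PDE* 5 (2019).
- [LT20] H. Lindblad, M. Taylor, Global stability of Minkowski space for the Einstein–Vlasov system in the harmonic gauge, *Arch. Ration. Mech. Anal.* 235 (2020).
- [OA26] OpenAI, Generic future inextendibility with square-integrable connection near a fixed Kerr spacetime, preprint, 2026.
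- [Ri13] H. Ringström, *On the topology and future stability of the universe*, Oxford University Press, 2013.
- [Sb22] J. Sbierski, On holonomy singularities in general relativity and the $C^{0,1}_{\rm loc}$-inextendibility of space-times, *Duke Math. J.* 171 (2022); arXiv:2007.12049.
- [SSW26] D. Shen, Y. Song, J. Wan, Weak null singularities for the Einstein–Vlasov system, arXiv:2611.15318.
- [Ta17] M. Taylor, The global nonlinear stability of Minkowski space for the massless Einstein–Vlasov system, *Ann. PDE* 3 (2017).
- [VR22] R. Velozo Ruiz, PhD thesis, University of Cambridge, 2022.
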